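\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\AA{\mathcal{A}}
\def\BB{\mathcal{B}}
\def\EE{\mathcal{E}}
\def\GG{\mathcal{G}}
\def\HH{\mathcal{H}}
\def\MM{\mathcal{M}}
\def\co{\colon\thinspace}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\eul}{eul}

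\begin{document}

\title{Linearity of smooth cyclic actions on $S^1\times S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth $4$-manifold homotopy equivalent to the product of a circle and a lens space of odd prime power order is topologically $h$-cobordant to such a product. For odd primes $p$ satisfying a class group condition, it follows that every free action of $\Z/p$ on $S^1\times S^3$ that preserves some smooth structure is topologically conjugate to a linear action. Without smoothness there are infinitely many conjugacy classes. The proof determines all of the $\rho$-invariants of an arbitrary cross-section, using the instantons of least energy on the infinite cyclic cover.
\end{abstract}
\maketitle

\section{Introduction}

An early achievement of surgery theory was the classification of free actions of odd order cyclic groups on spheres \cite[Chapter 14E]{Wall}. In each odd dimension greater than $3$ there are infinitely many fake lens spaces with a given such group, and they can be told apart by their $\rho$-invariants. In dimension $3$ there are none, by the work of Perelman \cite{MT}. They reappear, however, after crossing with a circle: topological surgery \cite{FQ} produces infinitely many closed $4$-manifolds in the homotopy type of $S^1\times L(n,q)$, whose infinite cyclic covers have the $\rho$-invariants of no lens space (see \cite{We,KS}). Khan \cite{Kh} classified these manifolds up to $h$-cobordism for odd $n$, and for square-free odd $n$ he classified the free actions of $\Z/n$ on $S^1\times S^3$ up to a finite ambiguity.

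This leaves the smooth version of the problem: which of the manifolds, and which of the actions, on Khan's list are smooth? The usual obstructions say nothing here. The Kirby--Siebenmann invariant vanishes, and every finite cover has $b_2=0$, so Donaldson's theorem cannot be applied to a cover as in \cite{FHMT}. In this paper we show that, for prime powers and up to $h$-cobordism, the only smooth examples are the linear ones. Write $\Cl_p$ for the ideal class group of $\Z[e^{2\pi i/p}]$, and $H_0(\Z/2;\Cl_p)$ for its coinvariants under complex conjugation.

\begin{theorem}\label{thm: main}
Let $n$ be a power of an odd prime, and let $X$ be a closed smooth $4$-manifold homotopy equivalent to $S^1\times L(n,q)$. Then $X$ is topologically $h$-cobordant to $S^1\times L(n,q')$ for some $q'$. If $n=p$ is prime and $H_0(\Z/2;\Cl_p)=0$, then $X$ is homeomorphic to $S^1\times L(p,q')$.
\end{theorem}

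The class group condition holds for all odd primes $p\le 151$ other than $29$ and $113$ \cite[Remark 1.4]{Kh}.

\begin{corollary}\label{cor: actions}
Let $p$ be an odd prime with $H_0(\Z/2;\Cl_p)=0$. A free action of $\Z/p$ on $S^1\times S^3$ is smooth in some smooth structure if and only if it is topologically conjugate to a linear action.
\end{corollary}

Our starting point is the work of Levine and Ruberman \cite{LR}. Extending an observation of Fr{\o}yshov \cite{Fr}, they showed that a Floer-theoretic invariant of a \emph{cross-section} $Y\subset X$, that is, a hypersurface dual to a generator of $H^1(X)$, is an invariant of a homology $S^1\times S^3$. Two features of their argument matter to us. First, it needs no control over $Y$, whose first Betti number may be large: one works with twisted coefficients and uses only the homology of the infinite cyclic cover. Second, a quantity that is merely monotone along the cover becomes rigid because the cover is periodic. We apply these ideas to the Chern--Simons functional, which is monotone along an instanton. Periodicity forces an instanton to converge to flat connections defined on the whole cover, so that the unknown flat connections on $Y$ never appear. The outcome, restated below as Theorem~\ref{thm: rho}, is the following.

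\begin{theorem}\label{thm: rho-intro}
Let $X$ be as in Theorem~\ref{thm: main}. There is a lens space $L$ such that $\rho(Y,\chi)=\rho(L,\chi)$ for every cross-section $Y$ and every character $\chi$ of $\Z/n$.
\end{theorem}

The proof has two steps. By Smith theory, some moduli space of $SU(2)$ instantons of charge $1/n$ on the infinite cyclic cover carries a nonzero virtual class. For each character $\chi$, we then regard this space as the reducible locus in a compact moduli space of rank $3$ instantons, and deduce that a certain $\chi$-twisted index is at most zero. These $n$ indices add up to zero. Hence they all vanish, and the resulting equations determine the $\rho$-invariants.

Several ingredients have a long history. Gauge theory on periodic ends is due to Taubes \cite{T87}, and Taniguchi \cite{Ta} has used it to study cross-sections that are homology spheres. Fixed points in the charge one moduli space were used to study group actions on closed $4$-manifolds by Furuta \cite{Fu}, Hambleton and Lee \cite{HL}, and Braam and Mati\'c \cite{BM}. The instantons on $\R\times L(n,q)$, which are our model, were described by Austin \cite{Au}. The principle that the link of a reducible solution cannot bound comes from Donaldson \cite{D83} and Fintushel and Stern \cite{FS}.

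We prove nothing about diffeomorphism types, and we do not treat $n$ that is even or has two prime factors; see Remark~\ref{rmk: composite}.

\section{Virtual classes and localization}

In this section, we record two consequences of the localization theorem. They allow us to avoid transversality altogether.

\subsection{Finite-dimensional reduction}

A \emph{Fredholm problem} is a smooth Fredholm section $s$ of a Hilbert bundle $\EE$ over a Hilbert manifold $\BB$, with compact zero set $\MM$ and oriented determinant line. Let $K$ be a compact Lie group, connected or of odd order, acting smoothly on these data. There is a finite-dimensional representation $F$ of $K$ and an equivariant bundle map $\lambda\co\BB\times F\to\EE$ whose image spans the cokernel of $Ds$ along $\MM$. A small invariant neighborhood $Z$ of $\MM\times\{0\}$ in
\[
\{(b,v)\in \BB\times F \mid s(b)=\lambda(b,v)\}
\]
is an oriented finite-dimensional $K$-manifold. The zero set of the projection $Z\to F$ is $\MM$, and $TZ-F$ restricts on $\MM$ to the index bundle of $Ds$. The Thom class of $F$ pulls back to a compactly supported equivariant class $\Theta$ on $Z$, and we set
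\[
\int_{[\MM]}\omega=\int_Z\Theta\,\omega .
\]
This is independent of the choices, and depends only on the restriction of $\omega$ to the \v Cech cohomology of $\MM$. It is an integer if $\omega$ is an ordinary integral class. When the index is zero, we write $\#\MM$ for the integral of $1$. If $K$ acts with finite stabilizers, integration over the orbifold $Z/K$ defines $\int_{[\MM/K]}$ with rational coefficients. See \cite{CMS} for these constructions.

If $S\subset K$ is a central circle or a central subgroup of odd prime order, then $Z^S\to F^S$ is a finite-dimensional reduction of the fixed problem $s^S\co\BB^S\to\EE^S$. The difference between the normal bundle of $Z^S$ and $F/F^S$ is the part of the index bundle on which $S$ acts nontrivially. We denote it by $\nu$. It is a sum of virtual complex bundles, one for each weight up to sign, and so the fixed problem inherits an orientation. We write $u$ for the degree $2$ generator of the cohomology of $BS$.

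\subsection{Localization}

\begin{lemma}\label{lemma: circle}
Let $K=K'\times S$, with $K'$ connected and $S$ a circle. Suppose that $K'$ acts on $\MM$ with finite stabilizers, and that every point of $\MM$ with infinite stabilizer in $K$ is fixed by $S$. Suppose also that $\nu$ has constant complex rank $r>0$. If $\omega_0\in H^*_{K'}(\MM^S;\Q)$ is such that $\omega_0\otimes 1$ is the restriction of a class $\omega\in H^*_K(\BB;\Q)$, then $\int_{[\MM^S/K']}\omega_0=0$.
\end{lemma}

\begin{proof}
We may assume that the degree of $\omega_0$ is the virtual dimension of $\MM^S/K'$. After shrinking $Z$, the quotient $Z/K'$ is an oriented orbifold with a circle action whose fixed set is $Z^S/K'$. The localization formula \cite{AB84,Me} equates the equivariant integral of $\Theta\omega$, which lies in $\Q[u]$, with a nonzero multiple of $\int_{[\MM^S/K']}\omega_0/e(\nu)$. For reasons of degree, the latter is a nonzero multiple of $u^{-r}\int_{[\MM^S/K']}\omega_0$.
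\end{proof}

\begin{lemma}\label{lemma: smith}
Let $K=S=\Z/p$, with $p$ an odd prime, and let $s$ have index $d\ge0$. Then in $\F_p[u,u^{-1}]$ we have
\[
\int_{[\MM^S]}\frac1{e(\nu)}=\begin{cases}\#\MM & d=0,\\ 0& d>0.\end{cases}
\]
An open and closed subset $\MM'\subset\MM^S$, on which the index of each weight is constant, contributes zero if all products of Chern classes of the weight summands of $\nu$ integrate to zero over $[\MM']$. If $\MM'$ has virtual dimension zero, it contributes a unit times $\#\MM'$.
\end{lemma}

\begin{proof}
The formula is the mod $p$ localization formula \cite{Ka} for the class $\Theta$, whose equivariant integral has degree $-d$. A summand of $\nu$ of weight $k$ and rank $r$ has Euler class $\sum_i c_i\,(ku)^{r-i}$, and the other statements follow by expanding the inverse.
\end{proof}

\section{Cross-sections and \texorpdfstring{$\rho$}{rho}-invariants}

\subsection{Topological preliminaries}

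From now on, $G$ is a cyclic group of odd order $n\ge1$ and $L_0$ is an oriented lens space with fundamental group $G$ (so $L_0=S^3$ if $n=1$). Let $X$ be a closed smooth $4$-manifold with a homotopy equivalence to $S^1\times L_0$, and let $M\simeq L_0$ be its infinite cyclic cover. For $H\subset G$, let $M_H$ be the cover of $M$ with fundamental group $H$. It is the infinite cyclic cover of a finite cover of $X$, so whatever we prove about $M$ applies to $M_H$.

We identify a unitary representation $\phi$ of $G$ with the associated flat bundle. We write $\phi(g)$ for the trace of $g$, and $h(\phi)$ for the multiplicity of the trivial representation. Thus $H_i(M;\phi)$ has dimension $h(\phi)$ for $i=0,3$, and vanishes otherwise.

Choose a connected cross-section $Y\subset X$. Its lifts $Y_k$ cut $M$ into cobordisms $W_k$ from $Y_k$ to $Y_{k+1}$. Let $W_{[k,l]}=W_k\cup\dots\cup W_l$ and $R_k=W_{[k,\infty)}$. The map $Y\to L_0$ has degree one, so $\pi_1(Y)\to G$ is onto. We write $\eul$ for the Euler characteristic.

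\begin{lemma}\label{lemma: topology}
There is an $r$ such that the following hold for all $\phi$ and $k$.
\begin{enumerate}
\item For $i=1,2$, the maps $H_i(W_k;\phi)\to H_i(W_{[k-r,k+r]};\phi)$ and $H_i(R_k;\phi)\to H_i(R_{k-r};\phi)$ are zero.
\item $H_*(R_k;\phi)$ is finite-dimensional, and $\eul(R_k;\phi)=\rank(\phi)\eul(R_k)$.
\item The $\phi$-twisted intersection form of every compact codimension $0$ submanifold of $M$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H_1(M;\phi)=H_2(M;\phi)=0$, we obtain (3) and, by periodicity, the first half of (1). The Mayer--Vietoris sequence shows that $H_i(Y_k;\phi)\to H_i(R_k;\phi)$ is onto for $i=1,2$, which gives the second half.

Both $Y_k$ and $M$ have the homotopy type of finite complexes. By Mayer--Vietoris again, the $\Z[G]$-chain complex of $R_k$ is a homotopy direct summand of a finite free complex, so it is equivalent to a finite projective complex. Finitely generated projective $\Z[G]$-modules are rationally free \cite{Sw}, and (2) follows.
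\end{proof}

\subsection{The invariants}

Since $\Omega_3(BG)=H_3(G)\cong\Z/n$, there is a compact, connected, oriented $4$-manifold $V$ over $BG$ whose boundary is $m>0$ copies of $Y$. The $\rho$-invariant \cite{APS} is
\begin{equation}\label{eq: rho}
\rho(Y,\phi)=\frac1m\bigl(\rank(\phi)\,\sigma(V)-\sigma(V;\phi)\bigr).
\end{equation}
Any two cross-sections become disjoint in $M$ after a deck translation. By Lemma~\ref{lemma: topology}(3) and Novikov additivity, $\rho(Y,\phi)$ is therefore independent of $Y$ (compare \cite{Ru}), and we denote it by $\rho(\phi)$. There is a unique function $\eta$ on $G\smallsetminus\{1\}$ such that
\begin{equation}\label{eq: eta}
\rho(\phi)=\frac1n\sum_{g\ne1}\eta(g)\bigl(\phi(g)-\rank(\phi)\bigr)\quad\text{for all }\phi.
\end{equation}

\begin{example}\label{ex: lens}
Let a generator $g_0$ of $G$ act on $\C^2$ with eigenvalues $e^{2\pi i s_1/n}$ and $e^{2\pi i s_2/n}$, where $s_1,s_2$ are units mod $n$. By \cite[Proposition 2.12]{APS}, the lens space $S^3/G$, with one of its two orientations, has
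\[
\eta(g_0^k)=\cot\frac{\pi ks_1}{n}\,\cot\frac{\pi ks_2}{n}.
\]
If $s_1=s_2=1$ and $\chi(g_0)=e^{2\pi i/n}$, this gives $\rho(\chi)=\pm(n-2)/n$. Thus the reduction of $\rho(\,\cdot\,,\chi)$ mod $\Z$, which is a homomorphism $\Omega_3(BG)\to\Q/\Z$ by \eqref{eq: rho}, is injective.
\end{example}

\section{Instantons on the infinite cyclic cover}

Fix a Riemannian metric on $X$ and lift it to all covers. Choose a smooth function $f\co M\to\R$ that increases by $1$ under the deck translation. We use Sobolev spaces $L^2_{k,\delta}$ with weight $e^{\delta|f|}$ on the ends, where $\delta>0$ is small.

\subsection{The index formula}

Consider a $4$-manifold with finitely many ends, each isometric to an end of $M$. Let $A$ be a unitary connection on it which is given on each end, outside a compact set, by a representation of $G$. The associated anti-self-duality complex is
\begin{equation}\label{eq: complex}
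L^2_{4,\delta}(\Lambda^0)\xrightarrow{d_A}L^2_{3,\delta}(\Lambda^1)\xrightarrow{d_A^+}L^2_{2,\delta}(\Lambda^+).
\end{equation}
By Taubes' criterion \cite[Lemma 4.3]{T87} (see also \cite[Section 2.2]{MRS}), this is Fredholm provided that the corresponding complexes on $X$, twisted by $\phi\otimes z$, are acyclic for $|z|=e^{\pm\delta}$. Here $z\in\C^*$ is the holonomy around $S^1$. For $|z|=1$ we have $H^+\subset H^2(X;\phi\otimes z)=0$, so $H^+=0$ for all $z$ near the unit circle. For $|z|\ne1$ we have $H^0=0$, and the Euler characteristic is zero. So \eqref{eq: complex} is Fredholm for all small $\delta>0$.

Let $j(A)$ be minus the complex Euler characteristic of \eqref{eq: complex}; it is unchanged if we add a term in $L^2_{3,\delta}$ to $A$. For a connection on $M$ with limits $\phi$ on the left and $\psi$ on the right, put
\[
i(A)=j(A)-h(\phi)-h(\psi),\qquad \kappa(A)=\frac1{8\pi^2}\int_M\tr(F_A\wedge F_A).
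\]
Thus $i(A)$ is the index of the complex in which $0$-forms are allowed to have parallel limits at both ends.

\begin{proposition}\label{prop: index}
We have
\[
i(A)=2\kappa(A)-\tfrac12\bigl(h(\phi)+h(\psi)\bigr)+\tfrac12\bigl(\rho(\psi)-\rho(\phi)\bigr).
\]
\end{proposition}

\begin{proof}
Let $V_\infty$ be the union of $V$ with $m$ copies of $R_0$, and let $\phi_V$ be the flat connection that $\phi$ determines on it. We first compute $j(\phi_V)$. All cohomology in this computation has coefficients in $\phi_V$. Clearly \eqref{eq: complex} has $H^0=0$.

If $a\in L^2_{3,\delta}$ and $d^+a=0$, then $da=0$ by Stokes' theorem. By Lemma~\ref{lemma: topology}(1), $a=d\xi$ far out on each end. The Poincar\'e inequality on the sets $W_{[k,k+1]}$ shows that $\xi$ differs from a parallel section by an element of $L^2_{4,\delta}$. Hence $a$ is cohomologous in \eqref{eq: complex} to a compactly supported form. A decaying $\xi$ with $d\xi$ compactly supported is itself compactly supported. So $H^1$ of \eqref{eq: complex} is $H^1_c(V_\infty)$, whose dimension we call $b^1_c$.

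The cokernel of $d^+$ is the space $\HH$ of closed self-dual forms in $L^2_{-\delta}$. Since $H^+$ vanishes on $X$ for $z$ near the unit circle, the periodic operator $d^+d^*$ on $M$ is invertible on $e^{\epsilon f}L^2$ for $|\epsilon|\le\delta$, and the inverses agree on compactly supported forms. Applying this to a cut-off of $\omega\in\HH$ shows that $\omega\in L^2_\delta$. By Lemma~\ref{lemma: topology}(1), $\omega$ is exact on $W_k$ for large $k$, and it has a primitive there that tends to zero with $k$. Cutting off this primitive exhibits $\omega$ as an $L^2$ limit of closed, compactly supported forms. Hence $\dim\HH\le b^+(V_\infty)$. Conversely, if a closed, compactly supported form $\gamma$ is orthogonal to $\HH$, then $\gamma-da$ is anti-self-dual for some $a\in L^2_{3,\delta}$, so $\gamma$ has nonpositive square. Thus $\dim\HH=b^+(V_\infty)$, and $j(\phi_V)=b^1_c-b^+$.

By Lemma~\ref{lemma: topology}(1), the cohomology at infinity of $V_\infty$ vanishes in degrees $1$ and $2$, and it has dimension $mh(\phi)$ in degree $0$. It follows that $H^2_c\cong H^2$ and that $b^1=b^1_c-mh(\phi)+b^0$. Also $b^3=b^1_c$ by duality. Combining these with parts (2) and (3) of the lemma gives
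\begin{equation}\label{eq: flat}
2j(\phi_V)=mh(\phi)-\rank(\phi)\eul(V_\infty)-\sigma(V;\phi).
\end{equation}
The same argument on $M$ shows that the flat connection $\phi$ there has $j=h(\phi)$.

After a translation, we may assume that $A=\phi$ to the left of $Y_1$. Let $A_V$ be the connection on $V_\infty$ equal to $\phi_V$ on $V$ and to $A$ on each copy of $R_0$. Excision along $\partial V$ gives
\[
j(\phi_V)+m\,j(A)=j(A_V)+m\,h(\phi).
\]
The connections $A_V$ and $\psi_V$ agree outside a compact piece of $V_\infty$. Excision to the double of that piece, together with the Atiyah--Singer formula, gives $j(A_V)=j(\psi_V)+2m\kappa(A)$. The result now follows from \eqref{eq: flat} and \eqref{eq: rho}.
\end{proof}

\subsection{Exponential decay}

By an \emph{instanton} we mean a unitary anti-self-dual connection of finite energy on $M$, of rank at most $3$. Write $e_k=\int_{W_k}|F_A|^2$.

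\begin{lemma}\label{lemma: decay}
There are positive constants $\epsilon,r,C,\gamma$ with the following property. Let $A$ be an instanton with $e_k\le\epsilon$ for all $k\ge k_0-r$. Then $A|_{R_{k_0}}$ is isomorphic to $\phi+a$, for a representation $\phi$ of $G$, where
\[
\|a\|_{C^4(W_k)}\le Ce^{-\gamma(k-k_0)}.
\]
The analogous statement holds on the left end. If $e_k\le\epsilon$ for all $k\in\Z$, then $A$ is flat.
\end{lemma}

\begin{proof}
Let $B=W_{[-1,1]}$. Choose generators $\gamma_0,\dots,\gamma_l$ of $\pi_1(B)$ such that $\gamma_0$ maps to a generator of $G$ and the others map to $1$. The loops $\gamma_0^n,\gamma_1,\dots,\gamma_l$ bound discs in a compact subset of $M$. For $r$ large, put $\epsilon_k=(\sum_{|i-k|\le r}e_i)^{1/2}$. For small $\epsilon$, elliptic regularity bounds $F_A$ and any fixed number of its derivatives by $O(\epsilon_k)$ on the $k$th translate of this compact set. So the holonomies around the translated generators are within $O(\epsilon_k)$ of a representation $\phi_k$ of $G$.

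Now use radial gauges on a finite cover of the translate of $B$ by convex balls. The connection forms are $O(\epsilon_k)$, and the transition functions are within $O(\epsilon_k)$ of those of $\phi_k$. Patching, we get a gauge on $W_{[k-1,k+1]}$ in which $A-\phi_k$ is $O(\epsilon_k)$ in $C^5$. Consecutive gauges differ on their overlap, whose fundamental group surjects onto $G$, by a nearly parallel transformation. As $G$ has finitely many representations of each rank, this transformation is within $O(\epsilon_k+\epsilon_{k+1})$ of an isomorphism $\phi_k\cong\phi_{k+1}$. Patching again, and enlarging $r$, we obtain $A=\phi+a$ on $R_{k_0}$ with $\|a\|_{C^4(W_k)}\le C\epsilon_k$.

Let $E_k=\sum_{i\ge k}e_i$. By Stokes' theorem, $E_k$ is up to sign the Chern--Simons integral $\int_{Y_k}\tr(a\wedge d_\phi a+\frac23a^3)$. Therefore
\[
E_{k+r+1}\le E_k\le C'\epsilon_k^2=C'(E_{k-r}-E_{k+r+1}),
\]
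and $E_k\le C''\epsilon$. This gives the exponential bound. If every $e_k\le\epsilon$, the gauge is defined on all of $M$, and Stokes' theorem shows that the energy is zero.
\end{proof}

We take $\delta<\gamma$. Every instanton now has flat limits, and $\kappa$ is its energy divided by $8\pi^2$. A rank one instanton is flat, since the intersection form of $M$ vanishes. Pulling back to the universal cover, where the limits become trivial, shows that
\begin{equation}\label{eq: quantum}
\kappa(A)\in\tfrac1n\Z .
\end{equation}

\subsection{Moduli spaces of least energy}

Let $\alpha,\beta$ be representations of $G$ of the same rank $N\in\{2,3\}$ and the same determinant. Consider a bundle $E$ on $M$ with a connection $A_0$ that has flat determinant, equals $\alpha$ on the far left and $\beta$ on the far right, and has $\kappa(A_0)=1/n$. If it exists, such a bundle is unique up to isomorphism respecting the ends, and $\alpha\not\cong\beta$ when $n>1$.

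Let $\AA=A_0+L^2_{3,\delta}(\Lambda^1\otimes\mathfrak{su}(E))$. Let $\GG$ be the group of automorphisms $g$ of determinant one with $d_{A_0}g\in L^2_{3,\delta}$. Taking limits gives a surjection $\GG\to\Gamma_\alpha\times\Gamma_\beta$, where $\Gamma_\alpha$ and $\Gamma_\beta$ are the centralizers in $SU(N)$; these are connected. Call the kernel $\GG_0$. The subgroup of $\GG$ with limit $1$ at one chosen end acts freely on $\AA$, and the quotient is a Hilbert manifold. So is the space $\BB^*$ of irreducible connections modulo $\GG$. See \cite[Section 7]{T87} and \cite[Chapter 4]{D02}.

To fix the position of an instanton, choose a smooth function $\ell\co M\to[-1,1]$ that equals $-1$ on the far left and $1$ on the far right. We require $\ell$ to be the second coordinate on a bicollar $Y_0\times[-\frac12,\frac12]$, and $|\ell|>\frac12$ elsewhere. On covers of $M$ we use the pullback of $\ell$. For $t\in(-1,1)$, define
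\[
c(A)=\frac{1}{8\pi^2\kappa(A)}\int_M\ell\,\tr(F_A\wedge F_A),\qquad s(A)=\bigl(F_A^+,\ c(A)-t\bigr).
\]
Let $\MM(\alpha,\beta)=s^{-1}(0)/\GG$; we will fix $t$ in Proposition~\ref{prop: collar}. When $N=2$, every solution is irreducible, since a reducible one would be flat. In that case $\MM(\alpha,\beta)$ is the zero set of a Fredholm section over $\BB^*$, of index $i(\ad A)-1$, where $\ad A$ is the complexified adjoint connection.

\begin{proposition}\label{prop: compact}
The determinant line of $s$ is orientable. If $n>1$, then $\MM(\alpha,\beta)$ is compact. If $n=1$, a sequence in $\MM(\alpha,\beta)$ with no convergent subsequence has a subsequence whose energy concentrates at a single point $x$ with $\ell(x)=t$.
\end{proposition}

\begin{proof}
The group $\GG_0$ is weakly equivalent to its subgroup of compactly supported elements. For $N=3$, obstruction theory and $\pi_4(SU(3))=0$ give
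\[
\pi_1(\AA/\GG_0)=\pi_0(\GG_0)=H^3_c(M;\Z)\cong G.
\]
This has odd order, so every real line bundle on $\AA/\GG_0$ is trivial. The connected group $\Gamma_\alpha\times\Gamma_\beta$ preserves an orientation. The case $N=2$ follows by adding a trivial line, which changes the linearization by a fixed operator and a complex linear one.

Given a sequence of solutions, use Lemma~\ref{lemma: decay} to translate each one so that $e_0>\epsilon$, and pass to an Uhlenbeck limit on compact sets. The limit contains a bubble, which has charge at least $1$, or is a non-flat instanton, which has charge at least $1/n$ by \eqref{eq: quantum}. The total charge is $1/n$, so no energy escapes to the ends. If the translations were unbounded, then $c$ would tend to $\pm1$ along a subsequence of the original sequence. So we may dispense with them. A bubble can occur only if $n=1$, and it then carries all of the energy. Otherwise the convergence is smooth on compact sets, and the uniform bound of Lemma~\ref{lemma: decay} improves it to convergence in $L^2_{3,\delta}$.
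\end{proof}

The bubbles on the universal cover $M_1$ are described by the collar theorem of Taubes and Donaldson (\cite{T82,D83}, \cite[Chapters 7 and 8]{DK}), in the form given for end-periodic manifolds in \cite{T87}. Let $\theta$ be the trivial $SU(2)$ connection. The theorem says that, for a relatively compact open set $U\subset M_1$ and small $\mu_0$, the charge one instantons concentrated near points of $U$ are regular, and are parametrized diffeomorphically by their center and scale, which range over $U\times(0,\mu_0)$.

Its proof is local near the bubble except for two inputs, and the number of ends is immaterial. One input is convergence in the weighted norms away from the bubble, which is supplied by Lemma~\ref{lemma: decay}. The other is the vanishing of $H^1$ and $H^+$ for the deformation complex of $\theta$. As in the proof of Proposition~\ref{prop: index}, the complex \eqref{eq: complex} with trivial coefficients on $M_1$ has $H^+=0$ and has $H^1$ spanned by $d\ell$. This class is killed once we allow functions with limits, so
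\begin{equation}\label{eq: trivial}
H^1=H^+=0 .
\end{equation}

Let $\widetilde Y\subset M_1$ be the preimage of $Y_0$; it is connected. The group $G$ acts on the moduli space $\MM(\theta,\theta)$ of $M_1$ by pullback.

\begin{proposition}\label{prop: collar}
For a suitable $t$, there is a compact $G$-invariant subset $\MM_0\subset\MM(\theta,\theta)$ containing all points with nontrivial stabilizer, with the following properties. Near the frontier $\partial\MM_0$, the section $s$ is transverse, $G$ acts freely, and $\MM_0$ is a $4$-manifold with boundary. Moreover, there is a $G$-map $\partial\MM_0\to\widetilde Y$ of degree $\pm1$.
\end{proposition}

\begin{proof}
Apply the collar theorem to a connected invariant neighborhood $U$ of $P=\widetilde Y\times[-\frac12,\frac12]$. The center and scale are defined by the metric, so the parametrization is equivariant. For small $\mu$, the function $c$ is within $\frac18$ of $\ell(\text{center})$ on $P\times(0,\mu]$. Let $t\in(-\frac18,\frac18)$ be a regular value of $c$ on $P\times\{\mu\}$, and let $\MM_0$ be the complement of $P\times(0,\mu)$ in $\MM(\theta,\theta)$. It is compact by Proposition~\ref{prop: compact}. Its frontier is a regular level set that separates the two boundary components of $P\times\{\mu\}$, and so projects to $\widetilde Y$ with degree $\pm1$.
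\end{proof}

Finally, we need to know the cohomology classes that can be integrated. Each end determines a flat limit, and hence, for each character $\chi$, vector bundles $\Hom_G(\chi,\alpha)$ and $\Hom_G(\chi,\beta)$ over $B\GG$. We call these the \emph{multiplicity bundles}.

\begin{lemma}\label{lemma: classes}
For $N=2$, the ring $H^*(B\GG;\Q)$ is generated by the Chern classes of the multiplicity bundles.
\end{lemma}

\begin{proof}
Each of $\Gamma_\alpha,\Gamma_\beta$ is $U(1)$ or $SU(2)$, and these Chern classes generate the polynomial ring $H^*(B\Gamma_\alpha\times B\Gamma_\beta;\Q)$. Consider the fibration
\[
B\GG_0\to B\GG\to B\Gamma_\alpha\times B\Gamma_\beta .
\]
The fiber is a direct limit of components of spaces of maps $W_{[-k,k]}\to BSU(2)$ fixed on the boundary. Rationally, $BSU(2)$ is $K(\Q,4)$. So, as in \cite[Section 5.1]{DK}, the fiber has the rational homology of $\prod_{i\ge1}K(H^{4-i}_c(M;\Q),i)$, which is that of $S^3$.

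The two $SU(2)$ bundles over $B\GG$ given by the limits are both isomorphic to the one given by evaluation at a point of $M$. Thus the nonzero class $c_2(\alpha)-c_2(\beta)$ on the base dies in $B\GG$, and the Euler class of the fibration is nonzero. It is then not a zero divisor, and the Gysin sequence shows that the cohomology of the base surjects onto that of $B\GG$.
\end{proof}

\section{Twisted indices}

Since the center of $\GG$ is finite, classes in $H^*(B\GG;\Q)$ define classes on $\BB^*$.

\begin{definition}
Let $n>1$. A pair $(\alpha,\beta)$ of representations $G\to SU(2)$ is \emph{essential} if $\int_{[\MM(\alpha,\beta)]}\omega\ne0$ for some $\omega\in H^*(B\GG;\Q)$.
\end{definition}

\subsection{The index inequality}

The following is the heart of the argument.

\begin{proposition}\label{prop: inequality}
Let $(\alpha,\beta)$ be essential, and let $A\in\MM(\alpha,\beta)$. Then $i(A\otimes\bar\chi)\le0$ for every character $\chi$ of $G$.
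\end{proposition}

\begin{proof}
Each of $\alpha,\beta$ is the sum of a character and its inverse, and $\alpha\not\cong\beta$. So they have no summand in common. Suppose that $\chi$ is not a summand of $\alpha$; otherwise, interchange the roles of the two ends in what follows.

Consider the rank $3$ problem with limits $\alpha\oplus\chi$ and $\beta\oplus\chi$. Let $\BB$ be the quotient of its space of connections by the gauge transformations with limit $1$ at the left end. The group
\[
K=\Gamma_\alpha\times S,\qquad S=\{\operatorname{diag}(z,z,z^{-2})\},
\]
finitely covers $\Gamma_{\alpha\oplus\chi}$, and so acts on $\BB$. By Proposition~\ref{prop: compact}, $s$ is a $K$-equivariant Fredholm problem on $\BB$. Call its zero set $\widehat\MM$.

A point of $\widehat\MM$ with infinite stabilizer is a reducible instanton, so it splits off a rank one instanton. That summand is flat, and is thus a character occurring in both $\alpha\oplus\chi$ and $\beta\oplus\chi$. It must therefore be $\chi$. The instanton is then $A\oplus\chi$ with $A\in\MM(\alpha,\beta)$ irreducible, and its stabilizer in $\Gamma_{\alpha\oplus\chi}$ is $S$. In particular, $\Gamma_\alpha$ acts on $\widehat\MM$ with finite stabilizers.

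The $S$-fixed connections near $\widehat\MM^S$ have the form $(A+b)\oplus(\chi-2b)$, where $A$ is an $SU(2)$ connection and $b$ is an imaginary $1$-form. The form $b$ is subject to the equation $d^+b=0$, and is taken modulo differentials of functions with limit zero on the left and arbitrary limit on the right. As in \eqref{eq: trivial}, this linear problem has $b=0$ as its unique, regular solution. Hence $\widehat\MM^S/\Gamma_\alpha$ is the Fredholm problem $\MM(\alpha,\beta)$, with an ineffective stabilizer $\pm1$ that multiplies all integrals by $\frac12$.

The bundle $\nu$ is the index of the off-diagonal part of the deformation complex, which has coefficients in $A\otimes\bar\chi$. Its $0$-forms have limit zero on the left and an arbitrary parallel limit on the right. Since $h(\alpha\otimes\bar\chi)=0$, the condition on the left is no restriction, and the complex rank of $\nu$ is $i(A\otimes\bar\chi)$.

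The multiplicity bundles of the rank $3$ problem are $K$-equivariant bundles on $\BB$. On $\widehat\MM^S$ they restrict to those of the rank $2$ problem, tensored with the character $z$ of $S$, plus a copy of $z^{-2}$ in the case of $\chi$. So each multiplicity bundle of the rank $2$ problem, with trivial $S$-action, is the restriction of a virtual $K$-bundle on $\BB$. By Lemma~\ref{lemma: classes}, every class in $H^*(B\GG;\Q)$ extends over $\BB$ as required in Lemma~\ref{lemma: circle}. If $i(A\otimes\bar\chi)$ were positive, that lemma would show that $(\alpha,\beta)$ is not essential.
\end{proof}

\begin{proposition}\label{prop: rigid}
If $(\alpha,\beta)$ is essential, then $\eta$ is the $\eta$-function of a lens space, and $\MM(\alpha,\beta)$ has virtual dimension zero.
\end{proposition}

\begin{proof}
We have $\kappa(A\otimes\bar\chi)=1/n$ and $h(\phi)=\frac1n\sum_g\phi(g)$. In Proposition~\ref{prop: index}, the term $2\kappa$ cancels the contribution of $g=1$, leaving
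\[
i(A\otimes\bar\chi)=\frac1{2n}\sum_{g\ne1}\bar\chi(g)\Bigl(\eta(g)\bigl(\beta(g)-\alpha(g)\bigr)-\alpha(g)-\beta(g)\Bigr).
\]
The sum of the right side over all $\chi$ is zero. By Proposition~\ref{prop: inequality}, every $i(A\otimes\bar\chi)$ therefore vanishes, and Fourier inversion gives
\begin{equation}\label{eq: key}
\eta(g)\bigl(\beta(g)-\alpha(g)\bigr)=\alpha(g)+\beta(g)\qquad(g\ne1).
\end{equation}

Write $\alpha(g_0^k)=2\cos(2\pi ka/n)$ and $\beta(g_0^k)=2\cos(2\pi kb/n)$, and set $s_1=a+b$ and $s_2=a-b$. Then \eqref{eq: key} reads
\[
\eta(g_0^k)\,\sin\frac{\pi ks_1}{n}\sin\frac{\pi ks_2}{n}=\cos\frac{\pi ks_1}{n}\cos\frac{\pi ks_2}{n}\qquad(0<k<n).
\]
The right side is nonzero because $n$ is odd. So $s_1$ and $s_2$ are units mod $n$, and $\eta$ is the function of Example~\ref{ex: lens}.

The adjoint connection has $\kappa=4/n$, and its limits have characters $\alpha^2-1$ and $\beta^2-1$. By Proposition~\ref{prop: index} and \eqref{eq: key},
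\begin{align*}
n\,i(\ad A)&=5+\sum_{g\ne1}\Bigl(1-\frac{\alpha(g)^2+\beta(g)^2}{2}+\frac{(\alpha(g)+\beta(g))^2}{2}\Bigr)\\
&=\sum_{g\in G}\bigl(1+\alpha(g)\beta(g)\bigr).
\end{align*}
Thus $i(\ad A)=1+h(\alpha\otimes\beta)=1$.
\end{proof}

\subsection{Existence of an essential pair}

\begin{proposition}\label{prop: exists}
Let $n>1$ be a power of an odd prime $p$. For every nontrivial subgroup $H\subset G$, there is a pair $(\alpha,\beta)$ of representations of $H$ whose moduli space on $M_H$ has virtual dimension zero and satisfies $\#\MM(\alpha,\beta)\not\equiv0\pmod p$.
\end{proposition}

\begin{proof}
Let $H'\subset H$ be the subgroup of index $p$, and consider a rank $2$ problem on $M_{H'}$ with limits $\alpha',\beta'$. Pullback by the deck group $S=H/H'$ preserves the limits and the charge, so $S$ acts on $\BB^*$. It preserves $s$ and, having odd order, the orientation.

Suppose that $[A]\in\BB^*$ is fixed. The automorphisms of $A$ covering elements of $S$ form an extension of $S$ by $\{\pm1\}$, and this extension has a unique splitting. So $A$ descends uniquely to $M_H$, with charge $1/|H|$. Conversely, non-flat instantons on $M_H$ pull back to irreducible ones. The fixed problem is therefore the disjoint union of the problems $\MM(\alpha,\beta)$ on $M_H$, where $\alpha,\beta$ restrict to $\alpha',\beta'$.

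On each of these, the weight summands of $\nu$ are the index bundles of the complexes with coefficients in $\ad A\otimes\chi$, for characters $\chi$ of $S$. Those complexes are defined equivariantly over all of $\AA$, so their rational Chern classes come from $B\GG$. By Lemma~\ref{lemma: smith}, a pair that is not essential contributes zero to the localization formula. By Proposition~\ref{prop: rigid}, an essential pair contributes a unit times $\#\MM(\alpha,\beta)$. It thus suffices to choose $\alpha',\beta'$ so that the total contribution is nonzero.

We induct on $|H|$. If $H'\ne1$, take the pair given by the inductive hypothesis. The total contribution is then $\#\MM(\alpha',\beta')$, which is nonzero mod $p$.

If $H'=1$, take $\alpha'=\beta'=\theta$. The virtual dimension is $8-3-1=4$, and we must cap off the space $\MM_0$ of Proposition~\ref{prop: collar}. The $3$-manifold $\partial\MM_0/H$ maps with degree $\pm1$ to $\widetilde Y/H$, so it represents a generator of $\Omega_3(BH)\cong\Z/p$. Every generator is represented by a lens space. Hence $\partial\MM_0$ is the boundary of a compact oriented $4$-manifold $Q$ on which $H$ acts with exactly one fixed point.

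Choose a finite-dimensional reduction along $\MM_0$ in which $\lambda$ vanishes near $\partial\MM_0$; this is possible because $s$ is transverse there. Near $\partial\MM_0$, the manifold $Z$ is the product of the moduli space with a ball $D\subset F$. Cut $Z$ along $\partial\MM_0\times D$ and attach $-Q\times D$, extending the map to $F$ by projection. The result is a finite-dimensional problem of index $4$ with compact zero set. By Lemma~\ref{lemma: smith}, its fixed contributions add up to zero. The fixed point of $Q$ contributes a unit, so the total contribution of the spaces $\MM(\alpha,\beta)$ is nonzero.
\end{proof}

We can now prove Theorem~\ref{thm: rho-intro}, in the following more precise form.

\begin{theorem}\label{thm: rho}
Let $n$ be a power of an odd prime, and let $X$ be a closed smooth $4$-manifold with a homotopy equivalence to $S^1\times L_0$. There is an oriented lens space $L=S^3/G$ such that $\rho(Y,\phi)=\rho(L,\phi)$ for every cross-section $Y$ and every representation $\phi$. Moreover, there is an orientation-preserving homotopy equivalence $X\to S^1\times L$ inducing the identity on $\Z\times G$.
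\end{theorem}

\begin{proof}
Proposition~\ref{prop: exists} with $H=G$ provides an essential pair, and Proposition~\ref{prop: rigid} provides $L$. By Example~\ref{ex: lens}, $L$ represents the same class in $H_3(G)$ as $Y$, and hence as $L_0$. So there is an orientation-preserving homotopy equivalence $L_0\to L$ inducing the identity on $G$ \cite[Section 29]{Co}.
\end{proof}

\begin{remark}\label{rmk: composite}
Propositions \ref{prop: inequality} and \ref{prop: rigid} hold for every odd $n$. The restriction to prime powers comes only from Proposition~\ref{prop: exists}, which controls $\#\MM(\alpha,\beta)$ modulo a single prime. If these counts were always $\pm1$, as in the linear case, the same induction would treat all odd $n$. We have not proved this.
\end{remark}

\section{Applications to group actions}

In this section, we combine Theorem~\ref{thm: rho} with topological surgery. We use the following facts, valid for odd $n$; see \cite[Section 3]{Kh}. There is a splitting
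\[
L_5^h(\Z\times G)\cong L_5^h(G)\oplus L^p_4(G),
\]
where the superscript $p$ means projective. The first summand vanishes, and the second is the sum of $L_4(1)$ and a free abelian group detected by the reduced multisignature. The projection to $L_4^p(G)$ is given by transversality in codimension one \cite{PR}. Thus the multisignature of the obstruction of a normal cobordism is that of a cross-section of the cobordism.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $\Phi\co X\to S^1\times L$ be the homotopy equivalence of Theorem~\ref{thm: rho}. Since $H^2(S^1\times L;\Z/2)=0$, topological normal invariants are detected by the signature. So there is a topological normal cobordism $U$ from the identity to $\Phi$. Let $x\in L_5^h(\Z\times G)=L_4^p(G)$ be its surgery obstruction.

By transversality, $U$ contains a cross-section $U_0$ that is a cobordism from $L$ to a cross-section $Y$ of $X$, and we may take $Y$ to be smooth. For every character $\chi$,
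\[
\sigma(U_0)-\sigma(U_0;\chi)=\rho(Y,\chi)-\rho(L,\chi)=0.
\]
Hence $x\in L_4(1)$. We can cancel $x$ by summing $U$, along interior circles generating $\Z$, with copies of $S^1$ times Freedman's $E_8$ manifold. Surgery on the interior of the $5$-manifold $U$ then produces an $h$-cobordism from $S^1\times L$ to $X$.

Now let $n=p$ be prime. In Khan's classification \cite[Theorem 1.7 and its proof]{Kh}, the homeomorphism types within an $h$-cobordism class of homotopy equivalences to $S^1\times L$ are indexed by the Siebenmann end obstruction of the infinite cyclic cover, which lies in $H_0(\Z/2;\Cl_p)$. When this group is zero, $X$ is homeomorphic to $S^1\times L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: actions}]
Linear actions are smooth. For the converse, we use \cite[Theorem 1.6]{Kh}: a free subgroup of order $p$ in the homeomorphism group of $S^1\times S^3$ is either conjugate to a rotation of the circle factor, or has orbit space homotopy equivalent to some $S^1\times L(p,q)$, and in the latter case its conjugacy class is determined by the homeomorphism type of the orbit space. If the action preserves a smooth structure, the orbit space is smooth. By Theorem~\ref{thm: main}, it is then homeomorphic to the orbit space of a linear action.
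\end{proof}

Theorem~\ref{thm: rho} also restricts the monodromy when the fundamental group is not a product. No orientability is assumed here.

\begin{proposition}\label{prop: bundle}
Let $n$ be a power of an odd prime, and let $X$ be a closed smooth $4$-manifold with Euler characteristic zero and fundamental group $\Z/n\rtimes\Z$. Then $X$ is homotopy equivalent to the mapping torus of an isometry of a lens space.
\end{proposition}

\begin{proof}
The universal cover of $X$ is homotopy equivalent to $S^3$ \cite[Theorem 11.1]{Hi}. So the infinite cyclic cover $M$ is homotopy equivalent to a lens space, and $X$ is homotopy equivalent to the mapping torus of the deck translation $T$. A self-equivalence of a lens space with $n>2$ is determined up to homotopy by its effect on the fundamental group \cite[Section 29]{Co}. Hence a finite cyclic cover of $X$ satisfies the hypothesis of Theorem~\ref{thm: rho}, and we obtain a lens space $L\simeq M$ with the same function $\eta$.

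The map $T$ takes one cross-section of $M$ to another, so $\eta\circ T_*=\pm\eta$, according to whether $T$ preserves orientation. By Atiyah and Bott \cite[Section 7]{AB68}, $\eta$ determines the oriented real representation that defines $L$. Thus the automorphism $T_*$ of $\Z/n$ is induced by an isometry of $L$, which is then homotopic to $T$.
\end{proof}

\begin{example}
The lens space $L(5,1)$ has an orientation-reversing self-equivalence, acting on $\Z/5$ by multiplication by $2$. The lens spaces homotopy equivalent to it are $L(5,\pm1)$, and neither has an orientation-reversing isometry. So the mapping torus of this self-equivalence is a Poincar\'e complex that is not homotopy equivalent to any closed smooth $4$-manifold, although it is finitely covered, up to homotopy, by $S^1\times L(5,1)$.
\end{example}

\end{document}
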